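\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ProofEnd}{\hfill$\square$\medbreak}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\begin{center}
{\LARGE\bf Harmonic Functions on Manifolds with\\[1ex]
Nonnegative Ricci Curvature\\[1ex]
and Volume Growth of a Given Order}\\[3ex]
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

{\bf We show that on a complete manifold with nonnegative Ricci curvature, the order of volume growth alone bounds the number of independent harmonic functions of a given polynomial growth, whatever the dimension of the manifold. From order four on, the bound is optimal up to a universal factor in the exponent.}

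\bigskip

Let $M^n$ be a complete noncompact manifold with nonnegative Ricci curvature, and let $\cH_q(M)$ be the space of functions satisfying
\begin{equation}
\Delta f=0\quad\text{and}\quad |f(x)|\le C\,(1+d(p,x))^q .
\end{equation}
By the gradient estimate of Cheng and Yau [ChgYau], this space contains only constants when $q<1$. The volume of $M$ grows at least linearly [Yau] and at most like $R^n$, so the {\em order of volume growth},
\begin{equation}\label{order}
\kappa=\liminf_{R\to\infty}\frac{\log \Vol(B_p(R))}{\log R},
\end{equation}
lies between $1$ and $n$. It can be far smaller than $n$.

Two theorems suggest that $\kappa$, rather than $n$, should govern $\cH_q(M)$. Li and Tam proved that $\dim\cH_1(M)\le k+1$ whenever $\Vol(B_p(R))=O(R^k)$ [LiTam]. Sormani proved that under linear volume growth every $\cH_q(M)$ consists of constants, unless $M$ splits off a line [So]. The first theorem concerns the lowest degree and the second the lowest order of volume growth. The following one covers all degrees and all orders.

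\begin{theorem}\label{main}
Let $M$ be a complete noncompact manifold, of any dimension, with nonnegative Ricci curvature and volume growth of order $\kappa$. Then for every $q>0$,
\begin{equation}\label{bound1}
\dim\cH_q(M)\ \le\ \min\Big\{e^{4\sqrt{\kappa q}},\ \ e^q\,(1+4\kappa/q)^q\Big\}.
\end{equation}
If $q<\kappa$, then also
\begin{equation}\label{bound2}
\dim\cH_q(M)\ \le\ \Big(1+\frac\kappa q\Big)^{q}\exp\Big(q\,\frac{\sqrt\kappa+\sqrt q}{\sqrt\kappa-\sqrt q}\Big).
\end{equation}
The same bounds hold for the larger space of solutions of the heat equation on $M\times(-\infty,0]$ with $|f(x,t)|\le C(1+d(p,x)+\sqrt{-t}\,)^q$.
\end{theorem}

For a fixed integer $q$ and large integers $\kappa$, the right side of (\ref{bound2}) exceeds $\dim\cH_q(\RR^\kappa)$ by a factor of at most $e\sqrt q+o(1)$. For fixed $\kappa$ and large $q$, on the other hand, (\ref{bound1}) is much larger than the Euclidean count. This cannot be avoided.

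\begin{theorem}\label{ex}
For every $\kappa>3$ there is $c>0$ with the following property. For every $q\ge1$ there is a complete noncompact manifold with nonnegative Ricci curvature such that
$$\Vol(B_p(R))=O(R^\kappa)\quad\text{and}\quad \dim\cH_q(M)\ge e^{c\sqrt q}.$$
\end{theorem}

\begin{corollary}\label{cor}
Let $h(\kappa,q)$ be the supremum of $\dim\cH_q(M)$ over all complete noncompact manifolds with nonnegative Ricci curvature and volume growth of order at most $\kappa$. There are universal constants $c,C>0$ such that for all $\kappa\ge4$ and $q\ge1$,
$$c\,q\log\big(1+\sqrt{\kappa/q}\,\big)\ \le\ \log h(\kappa,q)\ \le\ C\,q\log\big(1+\sqrt{\kappa/q}\,\big).$$
\end{corollary}

Yau's conjecture that $\cH_q(M)$ is finite dimensional was proved by Colding and Minicozzi [CoMin1]. The bound $C(n)q^{n-1}$ is due to them [CoMin2] and to Li [Li1]. Comparison with $\RR^n$ at integer degrees was recently shown to fail [OAI]. The upper bounds in these papers depend on $n$ through the volume doubling property, which is applied around every point, and slow growth of $\Vol(B_p(R))$ does not obviously improve it. To our knowledge, no bound depending only on $\kappa$ and $q$ was known even for $q=2$. For fixed $n$ and large $q$ the bound $C(n)q^{n-1}$ is better than (\ref{bound1}), so the dimension in Theorem~\ref{ex} has to grow with $q$. We do not determine the best constant in the exponent, and we make no claim of sharpness for $\kappa\le3$.

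The proof of Theorem~\ref{main} replaces volume doubling by an inequality between the gradients of the heat kernel in its two variables (Lemma~\ref{key}). This bounds the Hilbert--Schmidt norm of the heat semigroup on an asymptotic cone by the essential dimension of the cone alone (Lemma~\ref{trace}). That dimension is at most $\kappa$ on average over scales (Lemma~\ref{mean}). The comparison between volume growth and the dimension of asymptotic cones was raised by Ye, who proved a version of it for manifolds that are conic at infinity [Ye2], and who treated functions of linear growth when $\kappa<2$ [Ye1]. Counting by Gram determinants goes back to [CoMin1, Li1], and Gaussian inner products are used for this purpose in [CoMin3]. Other borrowed ideas are credited where they occur.

General references are [Li2] for harmonic functions and [Gig] for calculus on limit spaces.

\section{Background}

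For $\sigma\ge0$ let $M_\sigma$ denote $M$ with base point $p$, distance $e^{-\sigma}d$ and measure $\Vol/\Vol(B_p(e^\sigma))$. Let $\cX$ be the closure of $\{M_\sigma\}$ in the pointed measured Gromov--Hausdorff topology. It is compact, and its elements $(X,d,m,p)$ are $\mathrm{RCD}(0,n)$ spaces with $m(B_p(1))=1$. An {\em asymptotic cone} is a limit of $M_{\sigma_i}$ with $\sigma_i\to\infty$.

On $X\in\cX$ we write $P_t$ for the heat semigroup, $H_t(x,y)$ for the heat kernel, and
$$\mu_t=H_t(p,\cdot)\,m$$
for the heat kernel measure based at $p$. Until Section 4, constants $C$ may depend on $n$. None of them enters the final estimate. We use the following facts.

\medskip\noindent
(a) There is an integer $k=k(X)$, the {\em essential dimension}, such that at almost every point the only tangent cone is $\RR^k$ with Lebesgue measure [ChCo, CoNa]. The tangent module has dimension $k$ [GiPa]. The function $k$ is lower semicontinuous on $\cX$ [Kit].

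\medskip\noindent
(b) For each $\epsilon\in(0,1)$ there is $C=C(n,\epsilon)$ such that, with $d=d(x,y)$,
$$
H_t\ge\frac{e^{-d^2/((4-\epsilon)t)}}{C\,m(B_x(\sqrt t))},\qquad
H_t+\sqrt t\,|\nabla H_t|+t\,|\Delta H_t|\le\frac{C\,e^{-d^2/((4+\epsilon)t)}}{m(B_x(\sqrt t))}
$$
[JLZ, Dav]. In particular $|\nabla H_t|/H_t$ and $|\Delta H_t|/H_t$ grow more slowly than $e^{\delta d^2}$ for every $\delta>0$.

\medskip\noindent
(c) Along a convergent sequence of $\mathrm{RCD}(0,n)$ spaces, the heat kernels converge locally uniformly [AHT]. If uniformly Lipschitz functions converge locally uniformly and their Laplacians are bounded in $L^2_{loc}$, then the Laplacians converge weakly, and inner products of the gradients converge strongly in $L^r_{loc}$ for all $r<\infty$ [AH]. This applies to heat kernels.

\medskip\noindent
(d) A {\em test function} is a bounded Lipschitz function $f\in W^{1,2}$ with $\Delta f\in W^{1,2}$. Test functions have Hessians in $L^2$ and satisfy
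$$\tfrac12\Delta|\nabla f|^2-\langle\nabla f,\nabla\Delta f\rangle\ge|\Hess f|^2$$
weakly [Gig]. There are test cut-off functions for $B_x(R)\subset B_x(2R)$ with $R|\nabla\chi|+R^2|\Delta\chi|\le C$ [MoNa]. Consequently
\begin{equation}\label{hess}
\int_{B_x(1)}|\Hess f|^2\le C\int_{B_x(2)}\big(|\nabla f|^2+(\Delta f)^2\big).
\end{equation}
In general $\tr\Hess f\ne\Delta f$ on a limit space.

\medskip
Whenever we integrate by parts against a heat kernel, we insert these cut-off functions and let $R\to\infty$. The error terms vanish by (b).

Our basic estimate takes place on a smooth manifold. When $\phi$ is constant it reduces to a known consequence of the reverse Poincar\'e inequality, see [BaLe, Bam]. What matters for general $\phi$ is that $B$ appears with coefficient exactly one.

\begin{lemma}\label{key}
Let $M$ be complete with $\Ric\ge0$. Fix $x\in M$, $\tau>0$ and a subspace $E\subset T_xM$ of dimension $k\ge1$. Let $\xi(y)$ be the orthogonal projection of $\nabla_x\log H_\tau(x,y)$ to $E$. Let $\phi>0$ be smooth and bounded, with bounded gradient, and normalized by $\int\phi\,H_\tau(x,\cdot)=1$. Set
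$$A=\int|\xi|^2\phi\,H_\tau(x,\cdot),\qquad B=\int\frac{|\nabla\phi|^2}{\phi}\,H_\tau(x,\cdot).$$
Then
\begin{equation}\label{keyineq}
A\le B+\frac{2k}{\tau}\qquad\text{and}\qquad \sqrt A\le\sqrt B+\sqrt{\frac k{2\tau}} .
\end{equation}
\end{lemma}

\noindent{\bf Proof:}
Adding a small constant to $\phi$ and passing to the limit, we may assume $\inf\phi>0$. Let $e_1,\dots,e_k$ be an orthonormal basis of $E$. For $0<r\le\tau$ put $H=H_r(x,\cdot)$, let $\xi^a$ be the derivative of $\log H_r(x,\cdot)$ with respect to $x$ in the direction $e_a$, and put
$$\phi_r=P_{\tau-r}\phi,\qquad A(r)=\int|\xi|^2\phi_rH .$$
Note that $\int\phi_rH=1$ and $A(\tau)=A$. Both $H$ and $H\xi^a$ solve the heat equation, so $(\partial_r-\Delta)(H|\xi|^2)=-2H|\nabla\xi|^2$. Since $\phi_r$ solves the backward heat equation, $A(r)$ is locally absolutely continuous and
\begin{equation}\label{Aprime}
A'(r)=-2\int|\nabla\xi|^2\phi_rH .
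\end{equation}
From $|\nabla P_s\phi|\le P_s|\nabla\phi|$ we get $|\nabla P_s\phi|^2/P_s\phi\le P_s(|\nabla\phi|^2/\phi)$, and hence
\begin{equation}\label{Bmono}
\int\frac{|\nabla\phi_r|^2}{\phi_r}\,H\le B .
\end{equation}

We now use Bismut's formula [Hsu, Ch.~7]. For $G\in C_c^\infty(M)$ and $e\in T_xM$,
$$\langle\nabla P_rG(x),e\rangle=\mathbb E\,\langle\nabla G(\mathsf b_r),Q_re\rangle,$$
where $\mathsf b_r$ is the diffusion generated by $\Delta$ and started at $x$, and $Q_r$ is damped parallel transport along it. Since $\Ric\ge0$, the linear map $Q_r$ has norm at most one. Apply the formula with $G=\chi\phi_r\xi^a$ and $e=e_a$, where $\chi$ is a cut-off function, and sum over $a$. The left side becomes $\int\chi\phi_r|\xi|^2H$. On the right,
$$\sum_a\langle\nabla\xi^a,Q_re_a\rangle\le\sqrt k\,|\nabla\xi|,\qquad
\sum_a\xi^a\langle\nabla(\chi\phi_r),Q_re_a\rangle\le|\xi|\,|\nabla(\chi\phi_r)| .$$
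Let $\chi\to1$ and apply the Cauchy--Schwarz inequality with (\ref{Aprime}) and (\ref{Bmono}). For almost every $r$ we obtain
\begin{equation}\label{ode}
A(r)\le\sqrt{A(r)B}+\sqrt{-kA'(r)/2}.
\end{equation}

We may assume $A>B$. Then $A(r)>B$ on all of $(0,\tau]$ by (\ref{Aprime}). Since $A(r)-\sqrt{A(r)B}\ge(A(r)-B)/2$, inequality (\ref{ode}) gives
$$\Big(\frac1{A(r)-B}\Big)'\ge\frac1{2k}.$$
Integrating over $(0,\tau]$ proves the first inequality in (\ref{keyineq}). For the second, put $v=\sqrt{A(r)}-\sqrt B$. Then (\ref{ode}) gives $-v'\ge\sqrt{A(r)}\,v^2/k\ge v^3/k$, so $(v^{-2})'\ge2/k$, and we integrate again.
\ProofEnd

\section{Asymptotic Cones}

For $X\in\cX$ and $0<s<t$ define
\begin{equation}\label{Z}
Z_X(s,t)=\iint\frac{H_{t-s}(x,y)^2}{H_t(p,y)}\,dm(y)\,d\mu_s(x).
\end{equation}
This is the square of the Hilbert--Schmidt norm of $P_{t-s}:L^2(\mu_t)\to L^2(\mu_s)$. We have $Z_X\ge1$, because constants are preserved. On $\RR^k$ it equals $(t/(t-s))^k$.

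To see that the integral converges, let $a=d(p,x)/\sqrt s$ and $b=d(x,y)/\sqrt{t-s}$. Then $d(p,y)\le\sqrt s\,a+\sqrt{t-s}\,b$, and the quadratic form
$$a^2+2b^2-t^{-1}\big(\sqrt s\,a+\sqrt{t-s}\,b\big)^2$$
is positive definite. By (b) with $\epsilon$ small, the integrand has Gaussian decay in $(x,y)$. The decay is uniform over $\cX$ and over compact sets of $(s,t)$, and it persists when heat kernels are replaced by their gradients or Laplacians. So $Z_X(s,t)$ is continuous on $\cX$ by (c). Also, by dominated convergence,
\begin{equation}\label{Zzero}
Z_X(s,t)\to1\quad\text{as }s\to0\text{ and }t\to t_0>0,
\end{equation}
since $\mu_s$ concentrates at $p$.

\begin{lemma}\label{trace}
If $X$ is an asymptotic cone of $M$ of essential dimension $k$, then
$$\log Z_X(z,1+z)\le4kz\quad\text{for all }z>0,$$
$$\log Z_X(z,1+z)\le kz\,\frac{1+\sqrt z}{1-\sqrt z}\quad\text{for }0<z<1 .$$
\end{lemma}

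\noindent{\bf Proof:}
The cone is noncompact, so $k\ge1$. Let $M_{\sigma_i}\to X$. We first work on $M_{\sigma_i}$ and write $Z=Z_{M_{\sigma_i}}$ and $\tau=t-s$. For fixed $x$ put
$$\phi(y)=\frac{H_\tau(x,y)}{H_t(p,y)},\qquad
S(x)=\int\frac{\nabla_xH_\tau(x,y)\otimes\nabla_xH_\tau(x,y)}{H_t(p,y)}\,dm(y).$$
As $\tau<t$, the function $\phi$ and its gradient are bounded. Differentiating (\ref{Z}), and integrating by parts in $x$ and in $y$ respectively, gives
\begin{equation}\label{derivs}
\begin{aligned}
\partial_sZ&=2\int\tr S(x)\,d\mu_s(x),\\
\partial_tZ&=-2\iint\frac{|\nabla\phi|^2}{\phi}\,H_\tau(x,y)\,dm(y)\,d\mu_s(x).
\end{aligned}
\end{equation}

Lemma~\ref{key} implies that $A\le(1+\eta)B+c_\eta k/\tau$ for every $\eta\ge0$, where $c_0=2$ and $c_\eta=(1+1/\eta)/2$ for $\eta>0$. Apply this to a constant multiple of $\phi$, with $E$ spanned by eigenvectors for the $k$ largest eigenvalues of $S(x)$. Let $\lambda(x)$ be the sum of the remaining $n-k$ eigenvalues. Integrating in $x$ and using $Z\ge1$, we find
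\begin{equation}\label{transport}
\big(\partial_s+(1+\eta)\partial_t\big)\log Z\le\frac{2c_\eta k}{t-s}+2\int\lambda\,d\mu_s .
\end{equation}

We claim that the last integral tends to zero as $i\to\infty$. We may assume $k<n$. Then $\lambda\le n\,e_{k+1}(S)^{1/(k+1)}$, where $e_{k+1}$ is the elementary symmetric function of the eigenvalues. By the Cauchy--Binet formula,
$$e_{k+1}(S)=\frac1{(k+1)!}\int\det\big(\langle\nabla H_\tau(\cdot,y_a),\nabla H_\tau(\cdot,y_b)\rangle\big)_{a,b=0}^k\ \prod_{a=0}^k\frac{dm(y_a)}{H_t(p,y_a)} .$$
When the points $y_a$ converge, (c) shows that the determinant converges strongly in $L^1_{loc}$ to the corresponding determinant on $X$. That determinant is zero, since by (a) any $k+1$ vectors are linearly dependent almost everywhere. Gaussian decay controls the contribution of distant $y_a$, so $\int_{B_p(R)}e_{k+1}(S)\,dm\to0$ for every $R$. It also controls the contribution of distant $x$, because $\lambda\le\tr S$. This proves the claim, and shows that the convergence is bounded on compact sets of $(s,t)$.

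Suppose $\eta z<1$. Integrate (\ref{transport}) along the segment
$$(s,t)=\big(r,\ 1-\eta z+(1+\eta)r\big),\qquad r_0\le r\le z,$$
on which $t-s\ge1-\eta z$. Let $i\to\infty$, and then let $r_0\to0$ using (\ref{Zzero}). The result is
$$\log Z_X(z,1+z)\le\frac{2c_\eta kz}{1-\eta z}.$$
The choices $\eta=0$ and $\eta=z^{-1/2}$ give the lemma.
\ProofEnd

It remains to relate $k$ to the volume growth. On a smooth weighted manifold, $\Delta f-\tr\Hess f$ is the derivative along $\nabla f$ of the logarithm of the weight. The next lemma is a substitute for this fact, in which the weight is read off from the diagonal of the heat kernel. That idea is taken from [BGHZ], and the blow-up argument in the proof follows [AHPT].

\begin{lemma}\label{weight}
Let $X\in\cX$, $1\le t\le e^2$ and $0<\tau\le1$. Put $f=-\log H_t(p,\cdot)$ and $w_\tau(y)=-\log H_\tau(y,y)$. Then $\big|\int\langle\nabla f,\nabla w_\tau\rangle\,d\mu_t\big|\le C(n)$, and
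$$\lim_{\tau\to0}\int\langle\nabla f,\nabla w_\tau\rangle\,d\mu_t=\int(\Delta f-\tr\Hess f)\,d\mu_t .$$
\end{lemma}

\noindent{\bf Proof:}
For $y\in X$ write $u_s=H_s(y,\cdot)$ and $h=h(y)=H_\tau(y,y)$. For a symmetric tensor field $T$ and a function $g$, define
\begin{align*}
\cA_\tau(T,g)(y)=\frac1h\int g\,u_{\tau/2}^2
&+\frac2h\int_{\tau/2}^\tau\!\int g\,\big(\langle\nabla u_s,\nabla u_{\tau-s}\rangle+u_{\tau-s}\Delta u_s\big)\,dm\,ds\\
&-\frac4h\int_{\tau/2}^\tau\!\int T(\nabla u_s,\nabla u_{\tau-s})\,dm\,ds .
\end{align*}
By (b), $u_s+\sqrt\tau|\nabla u_s|+\tau|\Delta u_s|\le Ch$ for $\tau/2\le s\le\tau$, and $u_r+\sqrt r|\nabla u_r|\le Cu_{2r}$ for all $r$. Therefore
\begin{equation}\label{dom}
|\cA_\tau(T,g)|\le CP_{\tau/2}|g|+C\int_0^{\tau/2}\frac{P_{2r}(|T|+|g|)}{\sqrt{r\tau}}\,dr .
\end{equation}
Let $\|\cdot\|_*$ be the norm of $L^2(e^{-d(p,\cdot)^2/50}m)$. We have $\int P_rv\,d\mu_t=\int v\,d\mu_{t+r}$, and $H_{t+r}(p,\cdot)\le Ce^{-d(p,\cdot)^2/50}$ for $r\le1$. So (\ref{dom}) and Jensen's inequality give
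\begin{equation}\label{opbound}
\|\cA_\tau(T,g)\|_{L^2(\mu_t)}\le C(n)\big(\|T\|_*+\|g\|_*\big).
\end{equation}
By (b) and (\ref{hess}), $\|\Hess f\|_*+\|\Delta f\|_*\le C(n)$. The lemma therefore follows from two assertions:
\begin{gather}
\langle\nabla f,\nabla w_\tau\rangle=\cA_\tau(\Hess f,\Delta f),\label{hadamard}\\
\cA_\tau(T,g)\to g-\tr T\quad\text{in }L^2(\mu_t)\text{ as }\tau\to0,\label{limit}
\end{gather}
the second for all $T$ and $g$ of finite norm $\|\cdot\|_*$.

To prove (\ref{hadamard}) we may cut off, and assume by (\ref{opbound}) that $f$ is a compactly supported test function. Let
$$\Psi(s)=\int u_{\tau-s}\langle\nabla f,\nabla u_s\rangle\,dm,\qquad \tau/2\le s<\tau .$$
Then $\Psi(\tau/2)=-\frac12\int u_{\tau/2}^2\Delta f$. Write $u=u_s$ and $v=u_{\tau-s}$. Integration by parts and the definition of the Hessian give
\begin{align*}
\Psi'(s)&=-\int\big(\Delta v\,\langle\nabla f,\nabla u\rangle+\Delta u\,\langle\nabla f,\nabla v\rangle+v\,\Delta u\,\Delta f\big)\\
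&=\int\Big(2\Hess f(\nabla u,\nabla v)-\Delta f\,\big(\langle\nabla u,\nabla v\rangle+v\Delta u\big)\Big).
\end{align*}
For the other endpoint, put $g_z=\langle\nabla f,\nabla H_{\tau/2}(z,\cdot)\rangle$. The semigroup property gives
$$\Psi(s)=\int H_{s-\tau/2}(y,z)\,(P_{\tau-s}g_z)(y)\,dm(z).$$
As $s\to\tau$ this converges, in $L^1_{loc}$ as a function of $y$, to $\int H_{\tau/2}(y,z)g_z(y)\,dm(z)$. The limit equals $\frac12\langle\nabla f,\nabla h\rangle(y)$, because $h(y)=\int H_{\tau/2}(y,z)^2dm(z)$. Integrating $\Psi'$ and multiplying by $-2/h$ proves (\ref{hadamard}).

To prove (\ref{limit}), it suffices by (\ref{opbound}) and density to take $g$ bounded and $T$ the symmetric part of $\chi\,df_1\otimes df_2$, where $\chi$ is bounded and $f_1,f_2$ are test functions. Then $\cA_\tau(T,g)$ is uniformly bounded, so we only need convergence almost everywhere. Let $y$ be a point with tangent cone $\RR^k$ that is a Lebesgue point of $g$, $\chi$, $\langle\nabla f_1,\nabla f_2\rangle$ and $(\Delta f_j)^2$. Since
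$$\int u_{\tau/2}^2=h,\qquad\int\big(\langle\nabla u_s,\nabla u_{\tau-s}\rangle+u_{\tau-s}\Delta u_s\big)=0,$$
the terms containing $g$ converge to $g(y)$.

For the term containing $T$, blow up at $y$ by the factor $\tau^{-1/2}$. By (c), along subsequences the functions $(f_j-f_j(y))/\sqrt\tau$ converge to Lipschitz harmonic functions on $\RR^k$. These are linear, and the inner product of their gradients is $\langle\nabla f_1,\nabla f_2\rangle(y)$. The heat kernels converge together with their gradients, and the bounds leading to (\ref{dom}) allow us to pass to the limit under the integrals. On $\RR^k$ we have $\int\nabla u_s\otimes\nabla u_{\tau-s}=\frac h{2\tau}\mathrm{Id}$. So this term converges to $-\tr T(y)$.
\ProofEnd

Choose $L_i\to\infty$ so that the radii $e^{L_i}$ realize the lower limit in (\ref{order}). After passing to a subsequence, the probability measures
\begin{equation}\label{PP}
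\frac1{L_i}\int_0^{L_i}\delta_{M_\sigma}\,d\sigma
\end{equation}
converge weakly to a probability measure $\PP$ on $\cX$. It is concentrated on asymptotic cones. It is invariant under the continuous map $X\mapsto X'$ that divides distances by $e$ and the measure by $m(B_p(e))$. The function $G(X)=\log m(B_p(e))$ is continuous, and its integral against (\ref{PP}) telescopes, so
\begin{equation}\label{Gmean}
\int G\,d\PP=\kappa .
\end{equation}

\begin{lemma}\label{mean}
$\displaystyle\int k(X)\,d\PP(X)\le\kappa$.
\end{lemma}

\noindent{\bf Proof:}
On $X\in\cX$ put $f_t=-\log H_t(p,\cdot)$ and
$$\mathcal S(t)=\int f_t\,d\mu_t,\qquad I(t)=\int|\nabla f_t|^2d\mu_t,\qquad K_\tau(t)=\int w_\tau\,d\mu_t .$$
Integration by parts gives
$$\mathcal S'(t)=I(t)=\int\Delta f_t\,d\mu_t,\qquad K_\tau'(t)=\int\langle\nabla f_t,\nabla w_\tau\rangle\,d\mu_t .$$
By (b) and (c), $\mathcal S(t)$ and $K_\tau(t)$ are continuous functions of $X$, and $I(t)$ is a bounded Borel function of $X$. Replacing $X$ by $X'$ turns $\mathcal S(1)$ into $\mathcal S(e^2)-G$, turns $K_\tau(1)$ into $K_{e^2\tau}(e^2)-G$, and turns $I(1)$ into $e^2I(e^2)$. Write a bar for the mean with respect to $\PP$. By invariance and (\ref{Gmean}),
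\begin{equation}\label{three}
\overline{\mathcal S(e^2)-\mathcal S(1)}=\kappa,\qquad
\overline{K_{e^2\tau}(e^2)-K_\tau(1)}=\kappa,\qquad
\overline{e^2I(e^2)-I(1)}=0 .
\end{equation}

Next,
$$K_{e^2\tau}(e^2)-K_\tau(1)=\int(w_{e^2\tau}-w_\tau)\,d\mu_{e^2}+\int_1^{e^2}K_\tau'(t)\,dt .$$
The first integrand is bounded by $C(n)$, and as $\tau\to0$ it tends to $k$ at every point with tangent cone $\RR^k$. By Lemma~\ref{weight}, the last term is bounded by $C(n)$ and tends to $\mathcal S(e^2)-\mathcal S(1)-J$, where
$$J=\int_1^{e^2}\!\int\tr\Hess f_t\,d\mu_t\,dt .$$
So the first two identities in (\ref{three}) and dominated convergence give
\begin{equation}\label{Jk}
\overline J=\overline k .
\end{equation}

Finally we use the computation behind Ni's entropy formula [Ni]. The Bochner inequality in (d) gives $(\partial_t-\Delta)(H_t|\nabla f_t|^2)\le-2H_t|\Hess f_t|^2$ weakly, so $I'\le-2\int|\Hess f_t|^2d\mu_t$. The tangent module has dimension $k$, so
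$$|\Hess f_t|^2\ge\frac{\tr\Hess f_t}{t}-\frac k{4t^2}.$$
Integrating $(tI)'=I+tI'$ over $[1,e^2]$ now gives
$$e^2I(e^2)-I(1)\le\mathcal S(e^2)-\mathcal S(1)-2J+k .$$
Take means and use (\ref{three}) and (\ref{Jk}). The result is $0\le\kappa-\overline k$.
\ProofEnd

\section{Proof of Theorem \ref{main}}

Let $V$ be a space of finite dimension $D\ge1$ consisting of ancient solutions of the heat equation with the growth stated in the theorem. Harmonic functions are the solutions that do not depend on time. On $V$ consider the quadratic forms
$$\Gamma_t(f)=\int_Mf(\cdot,-t)^2\,d\mu_t .$$
By uniqueness for solutions of polynomial growth, $f(\cdot,-s)=P_{t-s}f(\cdot,-t)$ for $s<t$. Hence $\Gamma_t$ is nondecreasing in $t$, and is positive definite once $t$ is large. Fix a basis of $V$ and let $F(t)=\log\det\Gamma_t$. The growth condition and (b) give $\Gamma_t(f)\le C_f\,t^q$ for $t\ge1$, so
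\begin{equation}\label{Fgrowth}
F(t)\le Dq\log t+O(1).
\end{equation}

Take a basis $f_1,\dots,f_D$ that is orthonormal for $\Gamma_t$ and orthogonal for $\Gamma_s$. By the definition of the Hilbert--Schmidt norm, $\sum_j\Gamma_s(f_j)\le Z_M(s,t)$. The product of the numbers $\Gamma_s(f_j)$ is $e^{F(s)-F(t)}$. So the inequality of arithmetic and geometric means gives
\begin{equation}\label{amgm}
\log D\le\log Z_M(s,t)+\frac{F(t)-F(s)}{D}.
\end{equation}

Fix $z>0$ and put $s=ze^{2\sigma}$ and $t=(1+z)e^{2\sigma}$. Then $Z_M(s,t)=Z_{M_\sigma}(z,1+z)$. Average (\ref{amgm}) over $\sigma\in[\sigma_0,L_i]$, with $\sigma_0$ large and fixed, and let $i\to\infty$. The first term on the right converges to its mean with respect to $\PP$, because it is continuous on $\cX$. The second term telescopes, and by (\ref{Fgrowth}) the upper limit of its average is at most $q\log(1+1/z)$. Therefore
$$\log D\le\int\log Z_X(z,1+z)\,d\PP(X)+q\log(1+1/z).$$
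Both bounds in Lemma~\ref{trace} are linear in $k$, so Lemma~\ref{mean} yields
\begin{align}
\log D&\le4\kappa z+q\log(1+1/z)&&(z>0),\label{final1}\\
\log D&\le\kappa z\,\frac{1+\sqrt z}{1-\sqrt z}+q\log(1+1/z)&&(0<z<1).\label{final2}
\end{align}
The choices $z=\sqrt{q/(4\kappa)}$ and $z=q/(4\kappa)$ in (\ref{final1}) give the two bounds in (\ref{bound1}). The choice $z=q/\kappa$ in (\ref{final2}) gives (\ref{bound2}).
\ProofEnd

\section{Examples}

We build a manifold that looks like a three dimensional cone with boundary, together with a collapsing sphere of large dimension. Near the boundary the sphere shrinks quickly, and this allows a circle in the cone to become very long without creating negative Ricci curvature. Many Fourier modes along this circle then give harmonic functions of low degree. The device of trading a shrinking sphere for a growing circle comes from the examples of Nabonnand and Wei, as used by Pan and Wei [PaWei]. The passage from a weight to a sphere is as in [Lott], and the gluing is Perelman's [Per].

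\medskip\noindent{\bf Proof of Theorem \ref{ex}:}

\smallskip\noindent{\em Step 1. A weighted cone.}
Fix a small $a\in(0,\kappa-3)$. For $\tau\in\RR$, $0\le\theta\le\frac12$ and $\vartheta\in S^1$, consider the metric and the potential
$$g=e^{2\tau}\big(N(\theta)^2d\tau^2+d\theta^2+F(\theta)^2d\vartheta^2\big),\qquad\Phi=V(\theta)-a\tau .$$
Put $\nu=N'/N$ and $\varphi=F'/F$. In the orthonormal coordinate frame, the nonzero components of $e^{2\tau}(\Ric+\Hess\Phi)$ are
\begin{equation}\label{ricci}
\begin{aligned}
R_{\tau\tau}&=-N''/N-\nu\varphi+a/N^2+\nu V',\\
R_{\theta\theta}&=-N''/N-F''/F-(1+a)/N^2+V'',\\
R_{\tau\theta}&=\big((1+a)\nu-V'\big)/N,\\
R_{\vartheta\vartheta}&=-F''/F-\nu\varphi-(1+a)/N^2+\varphi V'.
\end{aligned}
\end{equation}
Let $N=1+\delta\theta^2$ and $F_0=\lambda^{-1}\sin\lambda\theta$, where $\lambda^2=1+2a$. For $F=F_0$ and $V=0$, the matrix (\ref{ricci}) is $a\,\mathrm{Id}+O(\delta)$. Fix $\delta>0$ so small that it is at least $\frac a2\mathrm{Id}$.

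Choose $b\in(0,\frac18)$ such that $\nu>b^2$ on $[\frac14,\frac12]$, and put $\theta_1=\frac12-b$. Let $\psi=e^{-1/(\theta-\theta_1)}$ for $\theta>\theta_1$, and $\psi=0$ otherwise. Then $\psi'\ge\psi/b^2$. Let $\chi$ be a smooth nondecreasing function equal to $0$ for $\theta\le\theta_1+b/3$ and to $1$ for $\theta\ge\theta_1+2b/3$. For a large parameter $L$ set
$$V'=L\psi,\qquad V(0)=0,\qquad F=F_0\,e^{\epsilon\sqrt L\,\chi}.$$
The terms of (\ref{ricci}) that contain $V$ form the matrix
$$L\begin{pmatrix}\nu\psi&-\psi/N\\-\psi/N&\psi'\end{pmatrix}\oplus(L\varphi\psi).$$
Since $\nu\psi'>\psi$ where $\psi>0$, and $\varphi\ge F_0'/F_0>0$, this matrix is nonnegative. On the support of $\chi'$ it is at least $cL\,\mathrm{Id}$, with $c>0$ independent of $L$ and $\epsilon$. Replacing $F_0$ by $F$ changes the other terms only on that support, and there by $O(\epsilon^2L+\sqrt L)$. So we can fix $\epsilon>0$, depending only on $a$, such that for all large $L$,
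\begin{equation}\label{BE}
\Ric+\Hess\Phi\ge\tfrac a2\,e^{-2\tau}g .
\end{equation}

\smallskip\noindent{\em Step 2. A convex domain.}
For $\theta_0>0$, the boundary of $\{\theta\le\theta_0\}$ has principal curvatures $e^{-\tau}\nu$ and $e^{-\tau}\varphi$, so it is strictly convex. The same holds for $\{\theta\le\theta_0(\tau)\}$ if $\theta_0(\tau)\in[\frac14,\frac12]$ has sufficiently small first and second derivatives.

We next cut off the vertex. As $a\to0$, the metric on $\{\theta\le\frac38\}$ converges smoothly to the Euclidean metric in polar coordinates, with $e^\tau=|x|$. In $\RR^3$, a large sphere centered on the axis and passing at distance one from the vertex has a cap that crosses the cone $\{\theta\le\frac14\}$, meeting its boundary transversally. For $a$ small this cap is still strictly convex for $g$. Let $\theta_0(\tau)$ equal $\frac14$ until past the cap, then increase slowly, and equal $\frac12$ for large $\tau$. Let $W$ be the part of $\{\theta\le\theta_0(\tau)\}$ beyond the cap, with the convex corner rounded.

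Then $W$ is complete and invariant under $O(2)$, and $\tau$ is proper and bounded below on it. Its boundary $\Sigma$ has principal curvatures at least $ce^{-\tau}$. Outside a compact set, $W$ is invariant under the dilations that translate $\tau$. In this step and the next, constants may depend on $L$.

\smallskip\noindent{\em Step 3. Closing up.}
On $W\times S^m$ take the metric $g+\rho^2g_{S^m}$, where $\rho=\beta e^{-\Phi/m}$. On vectors tangent to $W$ its Ricci tensor is $\Ric+\Hess\Phi-\frac1m\,d\Phi\otimes d\Phi$. By (\ref{BE}) this is positive once $m$ is large, and we fix such an $m\ge2$. On vectors tangent to $S^m$ the Ricci curvature is $(m-1)\rho^{-2}+O(e^{-2\tau})$, and there are no mixed terms. Since $\rho e^{-\tau}\le C\beta$, the Ricci curvature is positive for $\beta$ small.

Let $\mathcal D=\{x\in S^{m+1}:x_0\ge\frac12\}$. On $\Sigma\times\mathcal D$ take the metric
$$e^{2v}\big(g_\Sigma+\varrho^2g_{S^{m+1}}\big),\qquad \varrho=\tfrac2{\sqrt3}\,\rho,\qquad v=\Lambda\varrho^2e^{-2\tau}(x_0-\tfrac12).$$
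Its boundary is isometric to that of $W\times S^m$. To estimate curvatures at a point, rescale so that $e^\tau=1$ there. Before the conformal change, the Ricci tensor is $O(1)$ along $\Sigma$ and $m\varrho^{-2}+O(1)$ along $\mathcal D$, with no mixed terms. Also $|\nabla v|=O(\Lambda\beta)$, and up to an error $O(\Lambda\beta)$, the Hessian of $v$ is $-\Lambda x_0$ times the metric along $\mathcal D$. In dimension $n=m+3$ the conformal change adds
$$-(n-2)(\Hess v-dv\otimes dv)-\big(\Delta v+(n-2)|\nabla v|^2\big)\,\mathrm{Id}$$
to the Ricci tensor, and this is at least $\frac12(m+1)\Lambda-O(\Lambda\beta+\Lambda^2\beta^2)$. So the Ricci curvature is positive if we choose first $\Lambda$ large and then $\beta$ small.

In the same units, the second fundamental form of the boundary of $\Sigma\times\mathcal D$ is $O(\Lambda\beta)$ along $\Sigma$ and $1/(2\rho)+O(\Lambda\beta)$ along $S^m$. That of $W\times S^m$ is at least $c$ along $\Sigma$ and at least $-C$ along $S^m$. Neither has mixed terms, so their sum is positive definite for $\beta$ small. By Perelman's gluing lemma, the union of the two pieces can be smoothed near the interface keeping $\Ric>0$.

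As our interface is noncompact, we recall the argument. In normal coordinates the two metrics are $ds^2+g_s^\pm$ for $\pm s\ge0$. Extend both across $s=0$ and write $g^+_s-g^-_s=2sT$. The glued metric is $ds^2+\frac12(g_s^++g_s^-)+|s|T$, and $T$ is negative definite near $s=0$. Choose an even function $\gamma$ supported in $[-1,1]$ such that $|s|+\gamma(s)$ is smooth, $|\gamma'|\le1$, and $|\gamma|,|\gamma'|\le\gamma''$ for $s\ne0$. Replace $|s|$ by $|s|+\zeta$, where
$$\zeta=\sum_j\chi_j\,\delta_j\,\gamma(s/\delta_j)$$
and $\{\chi_j\}$ is an invariant, locally finite partition of unity on the interface. On either side the Ricci tensor changes by $-\frac12\zeta_{ss}\big(T+(\tr T)\,ds^2\big)\ge c\,\zeta_{ss}$, plus terms that involve at most one $s$-derivative of $\zeta$ or are $O(|\zeta|\zeta_{ss})$. Because $|\nabla\chi_j|\le C_j\sqrt{\chi_j}$, these terms are locally $o(1)\zeta_{ss}+o(1)$ as the $\delta_j$ tend to zero. So $\Ric>0$ is preserved if the $\delta_j$ are small enough.

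We obtain a complete manifold $M$ with $\Ric>0$ and an isometric action of $O(2)\times O(m+1)$. Extend $\tau$ to $\Sigma\times\mathcal D$ by projection. Then $1+d(p,\cdot)$ is comparable to $e^\tau$, and $\Vol\{\tau\le T\}\le Ce^{(3+a)T}$. Hence $\Vol(B_p(R))=O(R^\kappa)$.

\smallskip\noindent{\em Step 4. Harmonic functions.}
Let $r=|\partial_\vartheta|$ on $M$, and let $\ell$ be an integer with $1\le\ell\le e^{\epsilon\sqrt L}$. Exhaust $M$ by smooth invariant domains $\Omega_i$, and solve the Dirichlet problem on $\Omega_i$ with boundary values $r^\ell\cos\ell\vartheta$. By symmetry the solution has the form $U_i\cos\ell\vartheta$, where $U_i$ is invariant, vanishes on the axis $\{r=0\}$, and satisfies $\Delta U_i=\ell^2r^{-2}U_i$ off the axis. By the maximum principle, $U_i>0$ off the axis. For large $\tau$, and away from the glued region, the equation reads
\begin{equation}\label{Ueq}
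N^{-2}\big(U_{\tau\tau}+(1+a)U_\tau\big)+\omega^{-1}(\omega U_\theta)_\theta=\ell^2F^{-2}U,\qquad\omega=NFe^{-V}.
\end{equation}

Let $\mathcal I$ be an interval of length $1/L$ starting at $\theta_1+3b/4$. On $\mathcal I$ we have $|\omega'/\omega|\le CL$ and $\ell/F\le C$, with $C$ depending only on $a$. Let $\mu>0$ be the first eigenvalue of the Dirichlet problem
$$-\omega^{-1}(\omega y')'+\ell^2F^{-2}y=\mu N^{-2}y\quad\text{on }\mathcal I,$$
and let $y\ge0$ be its eigenfunction with maximum one. Testing with a sine function shows that $\mu\le C_1^2L^2$, where $C_1$ depends only on $a$. Let $\lambda_-<0<\lambda_+$ be the roots of $x^2+(1+a)x=\mu$. Then $\lambda_+\le C_1L$. For a fixed large $\tau_0$, the function
$$Y=\big(e^{\lambda_+(\tau-\tau_0)}-e^{\lambda_-(\tau-\tau_0)}\big)\,y(\theta)$$
solves (\ref{Ueq}), and vanishes for $\tau=\tau_0$ and on $\partial\mathcal I$. Choose a point $x_1$ with $\tau=\tau_0+1$ and $y(\theta)=1$, and normalize $U_i(x_1)=1$. Comparing $U_i$ with a multiple of $Y$ on $[\tau_0,T]\times\mathcal I$ gives
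\begin{equation}\label{minU}
\min_{\tau=T,\ \theta\in\mathcal I}U_i\le Ce^{\lambda_+T}
\end{equation}
whenever $T\ge\tau_0+1$ and $\{\tau\le T+1\}\subset\Omega_i$. Here and below, $C$ is independent of $i$ and $T$.

The bound (\ref{minU}) spreads over the whole level set $\{\tau=T\}$. Outside $\{\theta<\frac18\}$ we have $r\ge ce^T$. There the harmonic function $U_i\cos\ell\vartheta$ is positive on balls of radius $c'e^T$ centered on $\{\vartheta=0\}$, and we apply the Harnack inequality of [ChgYau] along a chain of boundedly many such balls. On $\{\theta\le\frac14\}$, the function $U_i/\theta^\ell$ is nonnegative, smooth and even in $\theta$. Regard $\theta$ as the radial variable of $\RR^{2\ell+2}$. By (\ref{Ueq}), this function solves a uniformly elliptic equation with bounded coefficients that do not depend on $\tau$, so the classical Harnack inequality applies.

Thus $U_i\le Ce^{\lambda_+T}$ on $\{\tau=T\}$, and by the maximum principle on $\{\tau\le T\}$. A subsequence of $U_i\cos\ell\vartheta$ converges to a nonzero element of $\cH_{C_1L}(M)$. Different values of $\ell$ give independent functions, and the constants give one more, so
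$$\dim\cH_{C_1L}(M)\ge e^{\epsilon\sqrt L}.$$
Taking $L=q/C_1$ proves the theorem for large $q$. For bounded $q\ge1$ we may take $M=\RR$ and decrease $c$.
\ProofEnd

\noindent{\bf Proof of Corollary \ref{cor}:}
The upper bound is (\ref{bound1}): use the first expression when $q\ge\kappa$ and the second when $q\le\kappa$.

For the lower bound, first let $q\ge\kappa$ and put $j=\lfloor\kappa/4\rfloor$. Take the manifold given by Theorem~\ref{ex} for order $4$ and degree $q/j$, and form the product of $j$ copies. It has volume growth $O(R^\kappa)$. Products of harmonic functions on the factors are harmonic, so
$$\log h(\kappa,q)\ge j\,c\sqrt{q/j}\ge c'\sqrt{\kappa q}.$$
Now let $q\le\kappa$. Divide the coordinates of $\RR^{\lfloor\kappa\rfloor}$ into $\lfloor q\rfloor$ groups of nearly equal size. The monomials that contain at most one coordinate from each group are harmonic and have degree at most $q$. Counting them gives $\log h(\kappa,q)\ge c\,q\log(1+\kappa/q)$.
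\ProofEnd

\end{document}
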